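\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newcommand{\F}{\mathbb{F}}

\title{A tight triangle removal lemma for graphs with one symmetric side}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix a prime $p$. Fox and Lov\'asz proved Green's arithmetic triangle removal lemma in $\F_p^n$ with a polynomial bound and found the optimal exponent $C_p$. In the language of graphs, their theorem concerns tripartite graphs all three of whose sides are Cayley graphs of $\F_p^n$. For general graphs no polynomial bound holds, and the known bounds are of tower type.

We prove that the same bound, with the same exponent, holds as soon as one side is a Cayley graph of $\F_p^n$. The other two sides may be arbitrary. If that side is only invariant under an action of $\F_p^n$ with $k$ orbits of equal size on each of its two parts, we lose a factor of $k$, and this is also essentially tight. The main tool is a universal form of Green's lemma with polynomial bounds: the elements to be deleted from each set can be chosen without knowing the other two sets. As an application, the multicolored sum-free bound passes to a finite group from every elementary abelian subgroup, normal or not. It follows that large symmetric and alternating groups give no bound below $3$ on the exponent of matrix multiplication in the framework of Cohn and Umans.
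\end{abstract}

\section{Introduction}

The triangle removal lemma of Ruzsa and Szemer\'edi \cite{RS} says that for each $\epsilon>0$ there is a $\delta>0$ such that a tripartite graph with parts of size $M$ and fewer than $\delta M^3$ triangles can be made triangle-free by deleting $\epsilon M^2$ edges. Fox \cite{Fox} showed that $1/\delta$ can be taken to be a tower of twos of height $O(\log(1/\epsilon))$. Behrend's construction \cite{Behrend} shows that it cannot be polynomial in $1/\epsilon$.

Green \cite{Green} proved an arithmetic analogue. Throughout, $p$ is a fixed prime and $N=p^n$. For $X,Y,Z\subset\F_p^n$, a \emph{triangle} in $X\times Y\times Z$ is a triple $(x,y,z)$ in this product with $x+y+z=0$. Green's lemma says that if there are fewer than $\delta N^2$ triangles, then deleting $\epsilon N$ elements destroys them all. Define $0<c_p<1$ and $C_p$ by
\[
p^{1-c_p}=\inf_{0<x<1}x^{-(p-1)/3}(1+x+\cdots+x^{p-1}),\qquad C_p=1+1/c_p .
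\]
For instance, $C_2\approx 13.239$. Building on the solution of the cap set problem \cite{CLP,EG,BCCGNSU}, Fox and Lov\'asz \cite{FL} proved that $\delta=(\epsilon/3)^{C_p}$ works and that the exponent is optimal.

Kr\'al', Serra, and Vena \cite{KSV} observed that Green's lemma is the special case of the graph lemma in which the three parts are copies of the group and each of the three bipartite sides is invariant under translation. It is natural to ask how much of this structure a polynomial bound needs. We show that one side is enough.

Let $\Gamma$ be a tripartite graph with parts $A,B,C$, each of size $M$, and let $k\ge1$. We call $\Gamma$ \emph{$k$-symmetric} if, for some $n$, the group $\F_p^n$ acts on $A$ and on $B$ so that the edges between $A$ and $B$ are preserved and every orbit has at least $M/k$ elements. Nothing is assumed about the edges that meet $C$. For example, $\Gamma$ is $1$-symmetric if $A$ and $B$ are copies of $\F_p^n$ and the adjacency of $a\in A$ and $b\in B$ depends only on $b-a$.

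\begin{theorem}\label{main}
Let $0<\epsilon<1$ and $\delta=(\epsilon/3)^{C_p}$. A $k$-symmetric graph with fewer than $\delta M^3/k$ triangles can be made triangle-free by deleting at most $\epsilon M^2$ edges.

This is essentially tight. For all positive integers $n$ and $k$ there are an $\epsilon>0$ and a $k$-symmetric graph with $M=kp^n$ from which $\epsilon M^2$ edges must be deleted, and which has at most $\epsilon^{C_p}M^{3+o(1)}/k$ triangles, where $o(1)$ tends to $0$ as $M\to\infty$. For $k=1$ this number is at most $\epsilon^{C_p-o(1)}M^3$.
\end{theorem}

The obstacle to using the result of \cite{FL} here is the following. In a $1$-symmetric graph, each vertex of $C$ gives an instance of Green's lemma, formed by its two neighborhoods and the set that defines the Cayley graph. Each instance may ask us to delete a different small part of that set, and together these parts may cover it. We overcome this by showing that the deletion can be decided once and for all.

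\begin{theorem}\label{universal}
For each $0<\epsilon<1$ there is a rule that assigns to every $X\subset\F_p^n$ a subset $X'\subset X$ with $|X\setminus X'|\le\epsilon N$, such that the following holds for all $X,Y,Z\subset\F_p^n$. If $X'\times Y'\times Z'$ contains a triangle, then
\begin{enumerate}
\item[(a)] there are at least $\epsilon^{2/c_p+o(1)}N^2$ triangles in $X\times Y\times Z$, and
\item[(b)] some element of $Y$ or of $Z$ lies in more than $\epsilon^{1/c_p+o(1)}N$ of them.
\end{enumerate}
The $o(1)$ terms depend only on $p$ and $\epsilon$, and tend to $0$ as $\epsilon\to0$. The rule commutes with translations, and the exponent in (b) is best possible.
\end{theorem}

Part (a) is Green's lemma with a polynomial bound and with the quantifiers exchanged: $X'$ is chosen before $Y$ and $Z$ are known. Part (b) gives the sharp exponent in Theorem \ref{main}.

Theorem \ref{main} also has consequences for nonabelian groups. A \emph{multiplicative matching} of size $m$ in a group $G$ is a list of triples $(x_i,y_i,z_i)_{i=1}^m$ such that $x_iy_jz_l=1$ if and only if $i=j=l$. In abelian groups these are the multicolored sum-free sets. Blasiak, Church, Cohn, Grochow, and Umans \cite{BCCGU} showed that the slice rank bounds for such matchings pass to $G$ from a normal subgroup; see also Sawin \cite{Sawin}. This says nothing about simple groups. We remove the normality assumption for elementary abelian subgroups.

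\begin{corollary}\label{groups}
If a finite group $G$ has a subgroup isomorphic to $\F_p^n$, then every multiplicative matching in $G$ has size at most $p^{-c_pn}|G|$. In particular, a multiplicative matching in the symmetric group on $\ell$ letters has size at most $0.919^{\lfloor \ell/3\rfloor}\,\ell!$.
\end{corollary}

Cohn and Umans \cite{CU} proposed to bound the exponent $\omega$ of matrix multiplication by embedding matrix products in group algebras, and symmetric groups were among their first examples. Embeddings in symmetric groups through three Young subgroups were ruled out in \cite{BCCGU}, and a barrier for groups of Lie type was proved in \cite{BCGPU}. To our knowledge, arbitrary embeddings in symmetric and alternating groups had not been ruled out. The definitions needed for the next statement are given in Section \ref{matrix}.

\begin{corollary}\label{omega}
For $\ell\ge1000$, no construction with the simultaneous triple product property in the symmetric or alternating group on $\ell$ letters gives a bound on $\omega$ below $3$.
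\end{corollary}

Our algebraic input is the method of Croot--Lev--Pach \cite{CLP} and Ellenberg--Gijswijt \cite{EG}, in the group algebra form due to Petrov \cite{Petrov}. We take from \cite{FL} the use of a random subspace whose dimension depends only on $\epsilon$, as well as the final product argument, which is credited there to \cite{KSS}. The closest earlier one-sided result that we know is the bound of Pohoata and Zakharov \cite{PZ} for skew corner-free sets in vector spaces. In our terms, it concerns a particular family of $1$-symmetric graphs in which no two triangles share an edge. The new step is to center the random subspace at each point $x\in X$, and to keep $x$ if its value under low degree polynomials is usually determined by the other points of $X$ in the sample.

Our results do not improve the known bounds for graphs without symmetry, or for Green's lemma in cyclic groups of prime order.

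Section \ref{lower} proves the lower bounds on the number of triangles, and Section \ref{upper} gives the matching examples. Section \ref{matrix} treats matrix multiplication, and Section \ref{remarks} contains some further consequences and questions.

\section{Proof of the lower bound}\label{lower}

It is convenient to work with edge-disjoint triangles.

\begin{theorem}\label{packing}
A $k$-symmetric graph with $\epsilon M^2$ edge-disjoint triangles has at least $\epsilon^{C_p}M^3/k$ triangles.
\end{theorem}

\begin{proof}[Proof that Theorem \ref{packing} implies the first part of Theorem \ref{main}]
Take a maximal family of edge-disjoint triangles. By Theorem \ref{packing} it has fewer than $\epsilon M^2/3$ members. Every triangle shares an edge with a member of the family, so it suffices to delete the edges of these members.
\end{proof}

As in \cite{FL}, it is enough to prove this with an error term in the exponent.

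\begin{theorem}\label{asymptotic}
A $k$-symmetric graph with $\epsilon M^2$ edge-disjoint triangles has at least $\epsilon^{C_p+o(1)}M^3/k$ triangles, where $o(1)$ depends only on $p$ and $\epsilon$ and tends to $0$ as $\epsilon\to0$.
\end{theorem}

We will deduce Theorem \ref{asymptotic} from Theorem \ref{universal}, for which we need three lemmas.

Let $V=\F_p^d$, and let $R=\F_p[V]$ be its group algebra. It has a basis $\{[v]:v\in V\}$, with $[u][v]=[u+v]$. Writing $t_i=[e_i]-[0]$ for the standard basis vectors $e_i$, we have
\[
R=\F_p[t_1,\ldots,t_d]/(t_1^p,\ldots,t_d^p).
\]
Let $I$ be the ideal spanned by the monomials of degree greater than $(p-1)d/3$. Nonzero monomials have degree at most $(p-1)d$, so $I^3=0$. For each $0<x<1$, the number of nonzero monomials of degree at most $(p-1)d/3$ is at most $x^{-(p-1)d/3}(1+x+\cdots+x^{p-1})^d$. Hence
\begin{equation}\label{dimension}
\dim R/I\le p^{(1-c_p)d}.
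\end{equation}

We say that $S\subset V$ \emph{determines} $v\in V$ if, in $R/I$, the element $[v]$ is a linear combination of the elements $[s]$ with $s\in S$. As $I$ is an ideal, $S$ determines $v$ if and only if $S-v$ determines $0$. (The points determined by $S$ form its finite degree Zariski closure, studied by Nie and Wang \cite{NW}, but we only need the definition just given.)

\begin{lemma}\label{algebra}
Suppose that each of $S_1,S_2,S_3\subset V\setminus\{0\}$ determines $0$. Then there are $u_i\in S_i\cup\{0\}$, not all zero, with $u_1+u_2+u_3=0$.
\end{lemma}

\begin{proof}
For each $i$ there is an $f_i\in I$ that is supported on $S_i\cup\{0\}$ and in which $[0]$ has coefficient $1$. We have $f_1f_2f_3=0$. The triple $(0,0,0)$ contributes $1$ to the coefficient of $[0]$ in this product, so some other triple must contribute as well.
\end{proof}

A \emph{$\sigma$-random} subset of a finite set includes each element independently with probability $\sigma$. The next lemma is a standard sampling argument; compare \cite{Karger,GW}.

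\begin{lemma}\label{sampling}
Let $T\subset V$, and let $S$ be a $\sigma$-random subset of $V$. The expected number of $v\in T$ that are not determined by $(S\cap T)\setminus\{v\}$ is at most $p^{(1-c_p)d}/\sigma$.
\end{lemma}

\begin{proof}
Let $F$ be the set of these $v$. The event $v\in F$ is independent of the event $v\in S$, so $\mathbb{E}|F\cap S|=\sigma\,\mathbb{E}|F|$. The elements $[v]$ with $v\in F\cap S$ are linearly independent in $R/I$. Thus $|F\cap S|\le p^{(1-c_p)d}$ by \eqref{dimension}.
\end{proof}

The third lemma lets two random sets avoid a sparse graph while each, viewed alone, reveals nothing about that graph. Its proof follows the thinning argument of Liggett, Schonmann, and Stacey \cite{LSS}.

\begin{lemma}\label{coupling}
Let $\Delta\ge1$ and $\sigma=1/(4\Delta)$. In a bipartite graph with parts $U,W$ and maximum degree at most $\Delta$, one can couple $\sigma$-random subsets $S_U\subset U$ and $S_W\subset W$ so that no edge joins them.
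\end{lemma}

\begin{proof}
Let $S_W$ be a $\sigma$-random subset of $W$, and let $Q$ be an independent $2\sigma$-random subset of $U$. Let $Q'$ consist of the vertices of $Q$ with no neighbor in $S_W$.

Fix $u\in U$, and let $E$ be an event of positive probability that specifies the set $Q'\setminus\{u\}$. Given $S_W$, the probability of $E$ is a product over $u'\ne u$. Adding a vertex $w$ to $S_W$ changes at most $\Delta$ of the factors. A factor can increase only if $E$ requires $u'\notin Q'$, and then it goes from $1-2\sigma$ to $1$. So the product increases by a factor of at most $(1-2\sigma)^{-\Delta}\le2$. By Bayes' rule,
\[
\mathbb{P}(w\in S_W\mid E)\le\frac{2\sigma}{2\sigma+(1-\sigma)}\le2\sigma .
\]
Given $E$, the vertex $u$ therefore has a neighbor in $S_W$ with probability at most $2\sigma\Delta=1/2$. The event $u\in Q$ is independent of the pair $(S_W,Q\setminus\{u\})$, which determines whether $E$ holds. Hence $\mathbb{P}(u\in Q'\mid E)\ge\sigma$.

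Now order $U$ and reveal $Q'$ one vertex at a time. Let $q_u$ be the conditional probability that $u\in Q'$, given what has been revealed before $u$. Averaging the last inequality gives $q_u\ge\sigma$. If $u\in Q'$, put $u$ in $S_U$ with probability $\sigma/q_u$, using fresh randomness. Whatever happened earlier, $u$ enters $S_U$ with probability exactly $\sigma$. So $S_U$ is $\sigma$-random, and it is contained in $Q'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{universal}]
For a positive integer $d$, put $j=\lceil\sqrt d\,\rceil$ and $\sigma=p^{-j}/4$. Take the least $d$ for which $40p^{j-c_pd}\le\epsilon$. As $\epsilon\to0$ we have
\[
p^d=\epsilon^{-1/c_p+o(1)},\qquad p^j=\epsilon^{-o(1)}.
\]
Let $\phi:V\to\F_p^n$ be a uniformly random linear map. We will repeatedly use that linearly independent vectors have independent, uniformly distributed images under $\phi$. For $x\in X$, let
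\[
P_X(x)=\{u\in V\setminus\{0\}:x+\phi(u)\in X\}.
\]
Let $S$ be a $\sigma$-random subset of $V\setminus\{0\}$, independent of $\phi$, and let $f(x)$ be the probability that $S\cap P_X(x)$ does not determine $0$. Our rule is
\[
X'=\{x\in X: f(x)\le1/10\}.
\]
It clearly commutes with translations.

\begin{claim}
We have $|X\setminus X'|\le\epsilon N$.
\end{claim}

\begin{proof}
Fix $\phi$, and write $f_\phi(x)$ for the corresponding conditional probability, with $f_\phi(x)=0$ for $x\notin X$. For $x_0\in\F_p^n$, let $T=\{v\in V:x_0+\phi(v)\in X\}$. If $v\in T$, then $P_X(x_0+\phi(v))=(T\setminus\{v\})-v$. Lemma \ref{sampling} therefore gives
\[
\sum_{v\in V}f_\phi(x_0+\phi(v))\le p^{(1-c_p)d}/\sigma .
\]
Averaging over $x_0$ and then over $\phi$, we get $\sum_{x\in X}f(x)\le p^{-c_pd}N/\sigma$. By Markov's inequality, $|X\setminus X'|\le40p^{j-c_pd}N\le\epsilon N$.
\end{proof}

Now fix a triangle $(x,y,z)\in X'\times Y'\times Z'$. Suppose that $S_1,S_2,S_3$ are random sets, each of which, conditioned on $\phi$, is a $\sigma$-random subset of $V\setminus\{0\}$. We are free to choose their joint distribution, and it may depend on $\phi$. By the union bound, with probability at least $7/10$ each of $S_1\cap P_X(x)$, $S_2\cap P_Y(y)$, and $S_3\cap P_Z(z)$ determines $0$. So by Lemma \ref{algebra}, with probability at least $7/10$ there are $u\in S_1\cup\{0\}$, $v\in S_2\cup\{0\}$, and $w\in S_3\cup\{0\}$, not all zero, such that
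\begin{equation}\label{move}
u+v+w=0,\qquad (x+\phi(u),\,y+\phi(v),\,z+\phi(w))\in X\times Y\times Z .
\end{equation}
Parts (a) and (b) come from two choices of the joint distribution.

\begin{claim}
There are at least $\frac7{10}p^{-2d}N^2$ triangles in $X\times Y\times Z$.
\end{claim}

\begin{proof}
Let $q=1-(1-\sigma)^{p-1}$, so $q\le(p-1)\sigma<1/4$. Independently for each line $L$ through $0$ in $V$, give $L$ each of the labels $1,2,3$ with probability $q$, and otherwise leave it unlabeled. If $L$ has label $i$, add to $S_i$ a $\sigma$-random subset of $L\setminus\{0\}$, conditioned to be nonempty. Then each $S_i$ is $\sigma$-random, and no line through $0$ meets two of them.

Consider $u,v,w$ as in \eqref{move}. If one of them were zero, the other two would be nonzero and lie on a common line through $0$, which is impossible. So $u$ and $v$ are nonzero and lie on different lines, that is, they are linearly independent. Let $\delta N^2$ be the number of triangles in $X\times Y\times Z$. For a fixed linearly independent pair $u,v$ and $w=-u-v$, the triple in \eqref{move} is a uniformly random triangle of $\F_p^n$, and it lies in $X\times Y\times Z$ with probability $\delta$. The union bound gives $p^{2d}\delta\ge7/10$.
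\end{proof}

\begin{claim}
Let $\rho=p^{-d-j}/20$. Some element of $Y$ or of $Z$ lies in more than $\rho N$ triangles of $X\times Y\times Z$.
\end{claim}

\begin{proof}
Suppose not. Given $\phi$, define a bipartite graph $H$ between two copies of $V$ by joining $v$ in the first copy to $w$ in the second if
\[
(x-\phi(v+w),\,y+\phi(v),\,z+\phi(w))\in X\times Y\times Z .
\]
Fix $v$ and condition on $\phi(v)$. If $w_1,\ldots,w_s$ are linearly independent modulo the span of $v$, then their images are still independent and uniform. By our assumption, they are all neighbors of $v$ with probability at most $\rho^s$. The same holds with the two copies exchanged.

We use this twice. First, the probability that $H$ has an edge $(0,w)$ with $w\ne0$ or an edge $(v,0)$ with $v\neq0$ is at most $2p^d\rho\le1/20$. Second, if a vertex $v$ has more than $p^j$ neighbors, then these do not lie in a subspace of dimension $j$, so some $j$ of them are linearly independent modulo the span of $v$. The probability that this happens for some vertex of $H$ is at most
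\[
2p^d(p^d\rho)^j=2\cdot20^{-j}p^{d-j^2}\le1/10 .
\]
Call $\phi$ \emph{sparse} if neither event occurs. Thus $\phi$ is sparse with probability at least $17/20$.

If $\phi$ is sparse, apply Lemma \ref{coupling} with $\Delta=p^j$ to $H$ without its two zero vertices. This gives $\sigma$-random sets $S_2$ and $S_3$ with no edge between them. If $\phi$ is not sparse, choose $S_2$ and $S_3$ independently. In both cases, choose $S_1$ independently of them. Since $7/10+17/20>1$, there is an outcome in which $\phi$ is sparse and there are $u,v,w$ as in \eqref{move}. Then $(v,w)\ne(0,0)$ is an edge of $H$. As $\phi$ is sparse, neither $v$ nor $w$ is zero. So this edge joins $S_2$ to $S_3$, a contradiction.
\end{proof}

We have $\frac7{10}p^{-2d}=\epsilon^{2/c_p+o(1)}$ and $\rho=\epsilon^{1/c_p+o(1)}$, which proves (a) and (b). The sharpness of (b) is shown in Section \ref{upper}.
\end{proof}

We now return to graphs. In the next proof, the set cut out of an orbit in $A$ by a vertex of $C$ is paired with every orbit in $B$, and the set describing a pair of orbits is paired with every vertex of $C$. Theorem \ref{universal} lets us clean each of these sets just once.

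\begin{proof}[Proof of Theorem \ref{asymptotic}]
Let $\F_p^n$ be the group that acts, and let $\tau$ be the number of triangles in the graph. Take the rule from Theorem \ref{universal} with $\eta=\epsilon/4$ in place of $\epsilon$, and let $\rho=\eta^{1/c_p+o(1)}$ be the quantity in part (b).

First delete every edge that meets $C$ and lies in more than $\rho M/k$ triangles. Each triangle has two edges that meet $C$, so this deletes at most $2\tau k/(\rho M)$ edges. Call the resulting graph $\Gamma_1$.

Choose a point $a_\alpha$ in each orbit $\alpha\subset A$ and a point $b_\beta$ in each orbit $\beta\subset B$. Writing $\sim$ for adjacency in $\Gamma_1$, define for $c\in C$
\begin{gather*}
X_{\alpha\beta}=\{x\in\F_p^n:a_\alpha\sim x\cdot b_\beta\},\\
Y_{c\alpha}=\{y\in\F_p^n:y\cdot a_\alpha\sim c\},\qquad
Z_{c\beta}=\{z\in\F_p^n:(-z)\cdot b_\beta\sim c\}.
\end{gather*}
The edges between $A$ and $B$ are invariant, so $y\cdot a_\alpha\sim(-z)\cdot b_\beta$ if and only if $-y-z\in X_{\alpha\beta}$. Hence the vertices $y\cdot a_\alpha$, $(-z)\cdot b_\beta$, and $c$ form a triangle of $\Gamma_1$ if and only if $(-y-z,y,z)$ lies in $X_{\alpha\beta}\times Y_{c\alpha}\times Z_{c\beta}$.

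Each point of $\beta$ arises from $N/|\beta|$ values of $z$, and $|\beta|\ge M/k$. So each element of $Y_{c\alpha}$ lies in at most $(\rho M/k)(N/|\beta|)\le\rho N$ triangles of this product. The same holds for each element of $Z_{c\beta}$. By Theorem \ref{universal}(b),
\begin{equation}\label{clean}
X_{\alpha\beta}'\times Y_{c\alpha}'\times Z_{c\beta}'\ \text{ contains no triangle, for all }\alpha,\beta,c.
\end{equation}

Now delete the edge between $y\cdot a_\alpha$ and $(-z)\cdot b_\beta$ if $-y-z\notin X'_{\alpha\beta}$, the edge between $y\cdot a_\alpha$ and $c$ if $y\notin Y'_{c\alpha}$, and the edge between $(-z)\cdot b_\beta$ and $c$ if $z\notin Z'_{c\beta}$. These conditions do not depend on the choice of $y$ and $z$ representing the vertices. Indeed, each of the three original sets is invariant under the stabilizers of the orbits in its subscript, and the rule commutes with translations. We delete at most $\eta|\alpha||\beta|$ edges between $\alpha$ and $\beta$, at most $\eta|\alpha|$ between $c$ and $\alpha$, and at most $\eta|\beta|$ between $c$ and $\beta$. This makes at most $3\eta M^2$ edges in total, and by \eqref{clean} no triangle remains.

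We must have deleted an edge from each of the $\epsilon M^2$ edge-disjoint triangles. Therefore
\[
\epsilon M^2\le\frac{2\tau k}{\rho M}+\frac{3\epsilon}{4}M^2,
\]
and so $\tau\ge\epsilon\rho M^3/(8k)=\epsilon^{C_p+o(1)}M^3/k$.
\end{proof}

It remains to remove the error term.

\begin{proof}[Proof of Theorem \ref{packing}]
If $\epsilon=1$, the graph is complete tripartite and has $M^3$ triangles. Suppose that $0<\epsilon<1$, and let $\tau$ be the number of triangles. For a positive integer $t$, form the tripartite graph with parts $A^t,B^t,C^t$ in which two vertices are adjacent if they are adjacent in every coordinate. It has exactly $\tau^t$ triangles, and the products of the given triangles form $\epsilon^tM^{2t}$ edge-disjoint ones. The coordinatewise action of $\F_p^{nt}$ shows that it is $k^t$-symmetric. By Theorem \ref{asymptotic},
\[
\tau^t\ge(\epsilon^t)^{C_p+o(1)}M^{3t}/k^t,
\]
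where $o(1)$ tends to $0$ as $t\to\infty$. Taking $t$-th roots and passing to the limit proves the theorem.
\end{proof}

In particular, Theorem \ref{packing} gives a power saving in the Ruzsa--Szemer\'edi problem for these graphs. If no two triangles of a $k$-symmetric graph share an edge, and there are $\epsilon M^2$ of them, then $\epsilon M^2\ge\epsilon^{C_p}M^3/k$. That is,
\begin{equation}\label{sixthree}
\epsilon\le(k/M)^{c_p}.
\end{equation}

\begin{proof}[Proof of Corollary \ref{groups}]
Given a multiplicative matching of size $m$, let $X$, $Y$, and $Z$ be the sets of its first, second, and third entries. Following \cite{KSV}, take three copies $A,B,C$ of $G$. Join $a$ to $b$ if $a^{-1}b\in X$, join $b$ to $c$ if $b^{-1}c\in Y$, and join $c$ to $a$ if $c^{-1}a\in Z$. The triangles of this graph are exactly the $m|G|$ triples $(g,gx_i,gx_iy_i)$, and no two of them share an edge. The given subgroup acts freely by left multiplication and preserves the edges. So the graph is $k$-symmetric with $k=|G|/p^n$, and \eqref{sixthree} gives $m/|G|\le p^{-c_pn}$.

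The symmetric group on $\ell$ letters contains $\lfloor\ell/3\rfloor$ disjoint $3$-cycles, which generate a copy of $\F_3^{\lfloor\ell/3\rfloor}$. Since $3^{1-c_3}<2.756$, we have $3^{-c_3}<0.919$.
\end{proof}

\section{Proof of the upper bound}\label{upper}

We now check that Theorem \ref{main} and Theorem \ref{universal}(b) are tight. The examples combine two known constructions.

\begin{theorem}[Kleinberg--Sawin--Speyer \cite{KSS}, Norin \cite{Norin}, Pebody \cite{Pebody}]\label{kss}
The group $\F_p^n$ contains a multiplicative matching of size $N^{1-c_p-o(1)}$, where $o(1)$ tends to $0$ as $n\to\infty$.
\end{theorem}

\begin{theorem}[Ruzsa--Szemer\'edi \cite{RS}, Behrend \cite{Behrend}]\label{rs}
For every positive integer $L$ there is a tripartite graph with parts of size $L$ that has $L^2e^{-O(\sqrt{\log L})}$ triangles and in which every edge lies in exactly one triangle.
\end{theorem}

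Apply the construction from the proof of Corollary \ref{groups} to the matching in Theorem \ref{kss}. We get a graph with parts of size $N$ and $N^{2-c_p-o(1)}$ pairwise edge-disjoint triangles, and with no other triangles. Take its coordinatewise product with the graph in Theorem \ref{rs} for $L=k$. The product has parts of size $M=kN$, and it is $k$-symmetric under translation in the first coordinate. Its triangles are again pairwise edge-disjoint. If there are $\epsilon M^2$ of them, then $\epsilon M^2$ edges must be deleted, and $\epsilon\ge N^{-c_p}M^{-o(1)}$. Thus $1/N\le\epsilon^{1/c_p}M^{o(1)}$, and the number of triangles is
\[
\epsilon M^2=\frac{\epsilon}{N}\cdot\frac{M^3}{k}\le\epsilon^{C_p}\,\frac{M^{3+o(1)}}{k}.
\]
For $k=1$ we have $\epsilon\le M^{-c_p}$ by \eqref{sixthree}, so the factor $M^{o(1)}$ is at most $\epsilon^{-o(1)}$. This completes the proof of Theorem \ref{main}.

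For Theorem \ref{universal}(b), let $X,Y,Z$ be the sets of entries of the matching in Theorem \ref{kss}, let $m$ be its size, and put $\epsilon=m/(4N)$. However we delete at most $\epsilon N$ elements from each set, a triangle survives. On the other hand, every element lies in exactly one triangle, and $1\le\epsilon^{1/c_p-o(1)}N$. So the exponent $1/c_p$ cannot be decreased.

\section{Matrix multiplication}\label{matrix}

A family $(A_i,B_i,C_i)_{i=1}^s$ of triples of nonempty subsets of a finite group $G$ has the \emph{simultaneous triple product property} if, for $a\in A_i$, $b\in B_i$, $b'\in B_j$, $c\in C_j$, $c'\in C_l$, and $a'\in A_l$, the equation
\[
(a^{-1}b)(b'^{-1}c)(c'^{-1}a')=1
\]
holds only when $i=j=l$, $a=a'$, $b=b'$, and $c=c'$. The case $s=1$ is the triple product property of \cite{CU}. Put $w_i=|A_i||B_i||C_i|$, and let $d_1,\ldots,d_\kappa$ be the degrees of the irreducible complex characters of $G$, where $\kappa$ is the number of conjugacy classes. Cohn, Kleinberg, Szegedy, and Umans \cite{CKSU} proved that the inequality
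\begin{equation}\label{cksu}
\sum_{i=1}^s w_i^{\lambda/3}\le\sum_{r=1}^\kappa d_r^{\lambda}
\end{equation}
holds for $\lambda=\omega$. One bounds $\omega$ by finding a family for which \eqref{cksu} fails for some $\lambda\in[2,3]$. The following theorem gives a condition under which there is no such family. The passage from these families to matchings is the idea used in \cite{BCCGNSU,BCCGU}, and we include it for completeness.

\begin{theorem}\label{barrier}
Suppose that $G$ has a subgroup isomorphic to $\F_p^n$. Then every family in $G$ with the simultaneous triple product property satisfies
\[
\sum_{i=1}^s w_i^{2/3}\le p^{-c_pn}|G|.
\]
If moreover $\kappa\le p^{3c_pn}$, then \eqref{cksu} holds for every $\lambda\in[2,3]$.
\end{theorem}

\begin{proof}
The property is preserved when $A_i,B_i,C_i$ are permuted cyclically for all $i$, and under direct products. For $\mathbf{i}\in\{1,\ldots,s\}^t$, write $A_{\mathbf i}=A_{i_1}\times\cdots\times A_{i_t}$, and similarly for $B$ and $C$. Then the triples
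\[
\big(A_{\mathbf i}\times B_{\mathbf j}\times C_{\mathbf l},\ \ B_{\mathbf i}\times C_{\mathbf j}\times A_{\mathbf l},\ \ C_{\mathbf i}\times A_{\mathbf j}\times B_{\mathbf l}\big)
\]
have the property in $G^{3t}$. Fix nonnegative integers $\mu_1,\ldots,\mu_s$ with sum $t$, and keep only the triples in which each of $\mathbf i,\mathbf j,\mathbf l$ has exactly $\mu_i$ entries equal to $i$, for every $i$. There are $K^3$ of these, where $K=t!/(\mu_1!\cdots\mu_s!)$, and in each of them all three sets have size $L=\prod_iw_i^{\mu_i}$. By the multinomial theorem, we can choose the $\mu_i$ so that
\[
KL^{2/3}\ge(t+1)^{-s}\Big(\sum_iw_i^{2/3}\Big)^t .
\]

On each kept triple of sets, place a copy of the graph from Theorem \ref{rs}. For each triangle $(a,b,c)$ in each copy, list the triple $(a^{-1}b,b^{-1}c,c^{-1}a)$. Suppose that the first entry of one listed triple, the second entry of another, and the third entry of a third have product $1$. By the simultaneous triple product property, the three corresponding edges form a triangle within one copy. Each edge lies in only one triangle, so the three listed triples are the same. We have thus found a multiplicative matching in $G^{3t}$. As $\log L=O(t)$, its size is $K^3L^2e^{-o(t)}$. Corollary \ref{groups}, applied to $G^{3t}$, gives
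\[
\Big(\sum_iw_i^{2/3}\Big)^{3t}e^{-o(t)}\le\big(p^{-c_pn}|G|\big)^{3t}.
\]
Letting $t\to\infty$ proves the first assertion.

Now suppose that $\kappa\le p^{3c_pn}$ and $2\le\lambda\le3$. Then
\[
\sum_iw_i^{\lambda/3}\le\Big(\sum_iw_i^{2/3}\Big)^{\lambda/2}\le\kappa^{-\lambda/6}|G|^{\lambda/2}\le\kappa^{1-\lambda/2}|G|^{\lambda/2}\le\sum_rd_r^\lambda .
\]
The third inequality uses $\lambda\le3$. The last follows from $\sum_rd_r^2=|G|$ and the power mean inequality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{omega}]
Both groups contain $\F_3^n$ with $n=\lfloor\ell/3\rfloor$. Since $3^{c_3}>3/2.756>e^{0.0848}$, we have $3^{3c_3n}\ge e^{0.0848(\ell-2)}$. In both groups, $\kappa$ is at most twice the number of partitions of $\ell$, so $\kappa\le2e^{\pi\sqrt{2\ell/3}}$. For $\ell\ge1000$ we have $\ln2+\pi\sqrt{2\ell/3}\le0.0848(\ell-2)$, and Theorem \ref{barrier} applies.
\end{proof}

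\section{Concluding remarks}\label{remarks}

The same deletion works for equations of every length. Write $X''=(X')'$, so that $|X\setminus X''|\le2\epsilon N$, and let $\delta=\epsilon^{2/c_p+o(1)}$ be the density in Theorem \ref{universal}(a). If $t\ge3$ and $x_1+\cdots+x_t=0$ has a solution in $X_1''\times\cdots\times X_t''$, then it has at least $\delta^{\lfloor t/2\rfloor}N^{t-1}$ solutions in $X_1\times\cdots\times X_t$. To see this, take the $\lfloor t/2\rfloor$ triples of indices $\{1,2,3\},\{3,4,5\},\ldots$, the last being $\{t-2,t-1,t\}$. Each index lies in at most two of them. For each triple in turn, add a uniformly random triangle to the three corresponding variables. By (a) and translation invariance, with probability at least $\delta$ each of the three moves up by at most one step in the chain $X_i''\subset X_i'\subset X_i$. The final tuple is a uniformly random solution of the equation, which gives the count. A polynomial bound for each fixed $t$, with the deletion depending on all $t$ sets, was proved by Fox, Lov\'asz, and Sauermann \cite{FLS}.

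Inequality \eqref{sixthree} also limits geometric constructions for the Ruzsa--Szemer\'edi problem. Suppose that $A$ and $B$ are sets of $M$ points in $\mathbb{R}^n$ with no zero coordinates, that both are closed under changing the signs of coordinates, and that adjacency between them depends only on distance. Then $\F_2^n$ acts freely on both and preserves adjacency. If no two triangles share an edge, there are therefore at most $2^{-c_2n}M^2$ triangles, however the third part is attached. So a loss that is exponential in the dimension, like the one in Behrend's construction, cannot be avoided by such graphs.

We do not know the best exponent in Theorem \ref{universal}(a). The example in Section \ref{upper} shows that it is at least $C_p=1+1/c_p$, and our proof gives $2/c_p$. The main open problem remains to decide whether Green's lemma in cyclic groups of prime order, or the triangle removal lemma itself, has a bound that is not of tower type. Our sample is a homomorphic image of $\F_p^d$, and we know of no substitute for it in those settings.

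\begin{thebibliography}{99}
\small

\bibitem{Behrend} F. A. Behrend, On sets of integers which contain no three terms in arithmetical progression, \emph{Proc. Nat. Acad. Sci. U.S.A.} 32 (1946), 331--332.

\bibitem{BCCGNSU} J. Blasiak, T. Church, H. Cohn, J. A. Grochow, E. Naslund, W. F. Sawin, and C. Umans, On cap sets and the group-theoretic approach to matrix multiplication, \emph{Discrete Anal.} (2017), Paper No. 3.

\bibitem{BCCGU} J. Blasiak, T. Church, H. Cohn, J. A. Grochow, and C. Umans, Which groups are amenable to proving exponent two for matrix multiplication?, arXiv:1712.02302.

\bibitem{BCGPU} J. Blasiak, H. Cohn, J. A. Grochow, K. Pratt, and C. Umans, Matrix multiplication via matrix groups, \emph{Proc. ITCS} (2023).

\bibitem{CKSU} H. Cohn, R. Kleinberg, B. Szegedy, and C. Umans, Group-theoretic algorithms for matrix multiplication, \emph{Proc. FOCS} (2005), 379--388.

\bibitem{CU} H. Cohn and C. Umans, A group-theoretic approach to fast matrix multiplication, \emph{Proc. FOCS} (2003), 438--449.

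\bibitem{CLP} E. Croot, V. F. Lev, and P. P. Pach, Progression-free sets in $\mathbb{Z}_4^n$ are exponentially small, \emph{Ann. of Math.} 185 (2017), 331--337.

\bibitem{EG} J. S. Ellenberg and D. Gijswijt, On large subsets of $\F_q^n$ with no three-term arithmetic progression, \emph{Ann. of Math.} 185 (2017), 339--343.

\bibitem{Fox} J. Fox, A new proof of the graph removal lemma, \emph{Ann. of Math.} 174 (2011), 561--579.

\bibitem{FL} J. Fox and L. M. Lov\'asz, A tight bound for Green's arithmetic triangle removal lemma in vector spaces, \emph{Adv. Math.} 321 (2017), 287--297.

\bibitem{FLS} J. Fox, L. M. Lov\'asz, and L. Sauermann, A polynomial bound for the arithmetic $k$-cycle removal lemma in vector spaces, \emph{J. Combin. Theory Ser. A} 160 (2018), 186--201.

\bibitem{GW} B. G\"artner and E. Welzl, A simple sampling lemma: analysis and applications in geometric optimization, \emph{Discrete Comput. Geom.} 25 (2001), 569--590.

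\bibitem{Green} B. Green, A Szemer\'edi-type regularity lemma in abelian groups, with applications, \emph{Geom. Funct. Anal.} 15 (2005), 340--376.

\bibitem{Karger} D. R. Karger, Random sampling and greedy sparsification for matroid optimization problems, \emph{Math. Programming} 82 (1998), 41--81.

\bibitem{KSS} R. Kleinberg, W. Sawin, and D. E. Speyer, The growth rate of tri-colored sum-free sets, \emph{Discrete Anal.} (2018), Paper No. 12.

\bibitem{KSV} D. Kr\'al', O. Serra, and L. Vena, A combinatorial proof of the removal lemma for groups, \emph{J. Combin. Theory Ser. A} 116 (2009), 971--978.

\bibitem{LSS} T. M. Liggett, R. H. Schonmann, and A. M. Stacey, Domination by product measures, \emph{Ann. Probab.} 25 (1997), 71--95.

\bibitem{NW} Z. Nie and A. Y. Wang, Hilbert functions and the finite degree Zariski closure in finite field combinatorial geometry, \emph{J. Combin. Theory Ser. A} 134 (2015), 196--220.

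\bibitem{Norin} S. Norin, A distribution on triples with maximum entropy marginal, \emph{Forum Math. Sigma} 7 (2019), e46.

\bibitem{Pebody} L. Pebody, Proof of a conjecture of Kleinberg--Sawin--Speyer, \emph{Discrete Anal.} (2018), Paper No. 13.

\bibitem{Petrov} F. Petrov, Combinatorial results implied by many zero divisors in a group ring, arXiv:1606.03256.

\bibitem{PZ} C. Pohoata and D. Zakharov, On skew corner-free sets, arXiv:2401.17507.

\bibitem{RS} I. Z. Ruzsa and E. Szemer\'edi, Triple systems with no six points carrying three triangles, in \emph{Combinatorics (Keszthely, 1976)}, Vol. II, North-Holland, 1978, 939--945.

\bibitem{Sawin} W. Sawin, Bounds for matchings in nonabelian groups, \emph{Electron. J. Combin.} 25 (2018), Paper No. 4.23.

\end{thebibliography}
\end{document}
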